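\documentclass[12pt]{amsart}

\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}

\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\Jac}{Jac}
\DeclareMathOperator{\Tor}{Tor}
\newcommand{\m}{\mathfrak{m}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\ZZ}{\mathbb{Z}}

\numberwithin{equation}{thm}

\begin{document}

\title{An irrational $F$-signature in every prime characteristic}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
For every prime $p$ we show that some strongly $F$-regular hypersurface over
$\overline{\mathbb{F}}_p$ has irrational $F$-signature, and that the $F$-signature
function of some principal ideal in a regular ring is irrational at a rational exponent.
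It follows that the colength function of a polynomial need not be a $p$-fractal, although
its $F$-jumping coefficients in $[0,1]$ are rational and finite in number.
\end{abstract}

\maketitle

\section{Introduction}

Let $k=\overline{\mathbb{F}}_p$, let $S=k[[z_1,\dots,z_n]]$ with maximal ideal $\m$, and let
$0\ne f\in\m$. The $F$-jumping coefficients of $f$ are the exponents $t$ at which the test
ideal $\tau(f^t)$ drops. They record which powers of $f$ lie in which Frobenius powers of
ideals, and they obey strong finiteness theorems.

\begin{thm}[\cite{BMS09}, \cite{KLZ09}, \cite{KLZ11}]
The $F$-jumping coefficients of $f$ in $[0,1]$ form a finite set of rational numbers. If $f$
has an isolated singularity, this set has at most $\dim_k S/\Jac(f)+1$ elements, where
$\Jac(f)$ is generated by $f$ and its partial derivatives.
\end{thm}

It is natural to ask whether the same rationality governs the \emph{lengths} attached to the
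powers of $f$. Write $\rk(\varphi\mid M)=\dim_k\varphi(M)$, and let $q$ run over the powers of
$p$. The \emph{$F$-signature} of the hypersurface $S/(f)$ and the \emph{$F$-signature
function} of $f$ are
\[
s(S/(f))=\lim_{q\to\infty}\frac{\rk(f^{q-1}\mid S/\m^{[q]})}{q^{n-1}},
\qquad
s(S,f^t)=\lim_{q\to\infty}\frac{\rk(f^{\lceil t(q-1)\rceil}\mid S/\m^{[q]})}{q^{n}}.
\]
The first numerator counts the free summands of the module of $q$th roots of $S/(f)$. The
$F$-signature goes back to \cite{SVdB97} and \cite{HL02}. It exists by \cite{Tu12}, and it is
positive exactly when the ring is strongly $F$-regular \cite{AL03}. The function $s(S,f^t)$ is
studied in \cite{BST12} and \cite{BST13}. It is positive exactly when $t$ is smaller than the
first $F$-jumping coefficient of $f$.

Whether the $F$-signature is always rational is a long-standing question; see \cite{Tu12}. It is
rational for tame quotient singularities and for toric rings \cite{HL02}, \cite{Si05}. Monsky and
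Teixeira \cite{MT04} proved that in two variables over a finite field the function
\[
\phi_f(a/q)=q^{-n}\dim_k S/(\m^{[q]}+(f^a))
\]
is a \emph{$p$-fractal}. This means that the functions $t\mapsto\phi_f((t+a)/q)$ on
$[0,1]\cap\ZZ[1/p]$, for all $q$ and $0\le a<q$, span a finite-dimensional $\QQ$-vector space.
On the other hand, a conjecture of Monsky \cite{Mo08} predicts that $uv+x^3+y^3+xyz$ has
$F$-signature $\frac23-\frac{5}{14\sqrt7}$ in characteristic $2$. Brenner \cite{Br13} found
irrational Hilbert--Kunz multiplicities, and Ajit \cite{Aj26} found irrational $F$-jumping
coefficients in rings that are not $\QQ$-Gorenstein. Those constructions do not yield an
irrational $F$-signature, and we are not aware of an earlier unconditional example in any
characteristic. We answer the question in all characteristics, already for hypersurfaces.

\begin{thm}[Main Theorem]
Let $p$ be any prime.
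\begin{enumerate}
\item[(a)] There is a polynomial $G$ over $k$, in at most $19$ variables, such that $S/(G)$ is
strongly $F$-regular and $s(S/(G))$ is irrational.
\item[(b)] For each power $b\ge3$ of $p$ there is a polynomial $G$ over $k$, in at most $19$
variables, such that $s(S,G^{1/(b-1)})$ is irrational.
\end{enumerate}
\end{thm}

These polynomials are of course defined over finite fields. Part (b) shows that the theorem of
Monsky and Teixeira does not extend to an arbitrary number of variables.

\begin{cor}\label{cor:fractal}
For every prime $p$ there is a polynomial $G$ over a finite field of characteristic $p$ for
which $\phi_G$ is not a $p$-fractal.
\end{cor}

The proof has three parts. In Section \ref{sec:jordan} we show that adding the binary form
$x^by-xy^b$ to an $F$-pure polynomial turns the generating series of its splitting numbers into
an $F$-signature. In Section \ref{sec:hk} we express arbitrary Hilbert--Kunz functions of $F$-pure
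hypersurfaces through splitting numbers. In Section \ref{sec:k3} we find two cones over one K3
surface, and four ideals in them, whose Hilbert--Kunz functions combine to give
$5\lfloor\sqrt3\,q\rfloor+\lfloor2\sqrt3\,q\rfloor$. The generating series of this sequence takes
irrational values because the digits of a quadratic irrational are not periodic.

Several ideas are borrowed. The use of Jordan blocks for sums of polynomials in disjoint
variables is due to Han and Monsky \cite{HM93}, and was applied to $F$-signatures in
\cite{CSTZ}. The idea of realizing values of Hilbert--Kunz series as rational combinations of
multiplicities appears in Monsky's conditional work in characteristic $2$ \cite{Mo09}. Irrational
ample cones were used as a source of irrationality by Cutkosky \cite{Cu86}, and Brenner
\cite{Br13} converted the cohomology of line bundles on a K3 surface into Hilbert--Kunz
functions. Our surface is a singular member of Wehler's family \cite{We88}.

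\section{A result on Jordan blocks}\label{sec:jordan}

Fix a power $b$ of $p$. From now on $q=b^e$ with $e\ge1$, and $\ell$ denotes dimension over $k$.
For a polynomial $f\in\m$ and an $\m$-primary ideal $K\subset S$, put
\[
\alpha_e(f)=q^{-n}\rk(f^{q-1}\mid S/\m^{[q]}),\qquad
\eta_e(f,K)=q^{-n}\ell\bigl(S/(K^{[q]}+(f))\bigr),
\]
\[
A_f(X)=\sum_{e\ge1}\alpha_e(f)X^e,\qquad H_{f,K}(X)=\sum_{e\ge1}\eta_e(f,K)X^e.
\]
Here $n$ is always the number of variables of the ring in which $f$ is considered. Both series
have bounded rational coefficients. We call $f$ \emph{$F$-pure} if $S/(f)$ is. By Fedder's
criterion \cite{Fe83}, this holds if and only if $\alpha_e(f)>0$ for one, equivalently every, $e$.
Flatness of Frobenius gives
\[
\rk(\varphi^{\mu}\mid S/K^{[q]})=\mu^n\rk(\varphi\mid S/K^{[q/\mu]})
\]
for $\varphi\in S$ and every power $\mu\le q$ of $p$. We use this without further comment.

Two pieces of linear algebra will be needed.

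\begin{lem}\label{lem:block}
Let $\varphi$ be a nilpotent operator on a finite-dimensional space $M$, let $\mu$ be a power of
$p$, and let $U=\varphi+T$ act on $M\otimes k[T]/(T^\mu)$. If $a=c\mu+r$ with $0\le r<\mu$, then
\[
\rk(U^a)=(\mu-r)\rk(\varphi^{c\mu}\mid M)+r\rk(\varphi^{(c+1)\mu}\mid M).
\]
In particular, the cokernel of $U$ has dimension $\ell(M/\varphi^\mu M)$, and the size of every
Jordan block of $U$ is divisible by $\mu$.
\end{lem}

\begin{proof}
Since $T^\mu=U^\mu-\varphi^\mu$, the space is $M[U]/(U^\mu-\varphi^\mu)=\bigoplus_{i<\mu}U^iM$.
The operator $U^a$ maps $U^iM$ onto $U^{i+r}\varphi^{c\mu}M$ if $i+r<\mu$, and onto
$U^{i+r-\mu}\varphi^{(c+1)\mu}M$ otherwise. This gives the formula, and $a=1$ gives the cokernel.
The number of blocks of size $a$ is $\rk U^{a-1}-2\rk U^a+\rk U^{a+1}$, which vanishes unless
$\mu$ divides $a$.
\end{proof}

\begin{lem}\label{lem:uv}
Let $Q$ be a power of $p$, and let $T$ act on $M$ with Jordan blocks of sizes $\lambda_i\le Q$.
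Then $(uv+T)^{Q-1}$ has rank $\sum_i\lambda_i^2$ on $M\otimes k[u,v]/(u^Q,v^Q)$.
\end{lem}

\begin{proof}
We may take $M=k[T]/(T^\lambda)$. The image is then the ideal generated by
\[
\zeta=(uv+T)^{Q-1}=\sum_{a<\lambda}(-T)^a(uv)^{Q-1-a}.
\]
This element is killed by $uv+T$, $u^\lambda$ and $v^\lambda$, so the image is a quotient of
$k[u,v]/(u^\lambda,v^\lambda)$. The socle generator $(uv)^{\lambda-1}$ of that ring sends $\zeta$
to $\pm T^{\lambda-1}(uv)^{Q-1}\ne0$. Hence the image has dimension $\lambda^2$.
\end{proof}

The section rests on the following property of the form
\[
g=x^by-xy^b .
\]

\begin{thm}\label{thm:g}
The Jordan blocks of $g$ on $k[x,y]/(x^q,y^q)$ have sizes $1,b,\dots,b^{e-1}$. The number of
blocks of size $b^j$ is $n_j$, where $n_0=b^2$ and $n_j=(b^2-1)b^j$ for $j\ge1$.
\end{thm}

\begin{proof}
If $e=1$, then $g$ acts as zero. Let $e\ge2$ and put $\ell_a=\ell(k[x,y]/(x^q,y^q,g^a))$. Let
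$\mu=b^j$ with $1\le j\le e-1$, let $\nu=\mu/b$, and let $\nu\le a\le\mu$. We claim that
\begin{equation}\label{eq:ella}
\ell_a=\mu^2+(b+1)(q-\mu)a.
\end{equation}
The form $g$ is the product of the $b+1$ linear forms vanishing at the points of
$\PP^1(\mathbb{F}_b)$. So we can write $x^{q/\mu}y-xy^{q/\mu}=gc$ and
$x^{q/\nu}y-xy^{q/\nu}=gc'$. Raising these equations to the powers $\mu$ and $\nu$ shows that
\[
(y^\mu,\ -x^\mu,\ -g^{\mu-a}c^\mu)\qquad\text{and}\qquad
(g^{a-\nu}y^\nu,\ -g^{a-\nu}x^\nu,\ -c'^{\,\nu})
\]
are syzygies of $(x^q,y^q,g^a)$. Their degrees are $m_1=q+\mu$ and $m_2=q-\mu+a(b+1)$. The minor
formed by their first two entries is $g^{a-\nu}(x^\mu y^\nu-x^\nu y^\mu)=g^a$. The vector of
signed minors is proportional to $(x^q,y^q,g^a)$, so it equals that vector. By the
Hilbert--Burch theorem the two syzygies give a free resolution, and therefore
\[
\ell_a=\tfrac12\bigl(m_1^2+m_2^2-2q^2-a^2(b+1)^2\bigr).
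\]
This is \eqref{eq:ella}.

The number of blocks of size at least $a$ is $\ell_a-\ell_{a-1}$. By \eqref{eq:ella} it equals
$b^2+(b+1)(q-b)$ for $a=1$, and $(b+1)(q-\mu)$ for $\nu<a\le\mu$. It is zero for $a>q/b$, since
$\ell_{q/b}=q^2$. Taking differences gives the numbers $n_j$.
\end{proof}

\begin{cor}\label{cor:g}
Let $f\in S$ be an $F$-pure polynomial, let $K\subset S$ be $\m$-primary, and put $S'=S[[x,y]]$
and $N(X)=\sum_{j\ge0}n_jX^j=1+\frac{b^2-1}{1-bX}$.
\begin{enumerate}
\item[(i)] The ring $S'/(f+g)$ is strongly $F$-regular, with $F$-signature
$(b^2-1)A_f(b^{-1})$.
\item[(ii)] If $b\ge3$, then
$s\bigl(S',(f^{b-1}+g)^{1/(b-1)}\bigr)=(b+1)(b-2)A_f(b^{-2})$.
\item[(iii)] We have $H_{f+g,\,K+(x,y)}(X)=N(X/b^2)\,H_{f,K}(X/b^2)$.
\end{enumerate}
\end{cor}

\begin{proof}
Decompose $k[x,y]/(x^q,y^q)$ by Theorem \ref{thm:g}, and apply Lemma \ref{lem:block} to each
block. Let the block have size $\mu=b^j$.

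(i) For $a=q-1$ we have $c=q/\mu-1$ and $r=\mu-1$. Since $f^q\in\m^{[q]}$, the block contributes
$\rk(f^{q-\mu}\mid S/\m^{[q]})=q^n\alpha_{e-j}(f)$ to the rank of $(f+g)^{q-1}$. So $f+g$ is
$F$-pure, and in particular $S'/(f+g)$ is reduced. Its $F$-signature is
\[
\lim_{e\to\infty}\frac1q\sum_{j=0}^{e-1}n_j\alpha_{e-j}(f)=(b^2-1)\sum_{i\ge1}b^{-i}\alpha_i(f).
\]
This is positive, so the ring is strongly $F$-regular by \cite{AL03}.

(ii) Take $\varphi=f^{b-1}$ and $a=(q-1)/(b-1)$. Then $c=(q/\mu-1)/(b-1)$ and $r=(\mu-1)/(b-1)$.
We have $\varphi^{c\mu}=f^{q-\mu}$ and $\varphi^{(c+1)\mu}\in(f^q)$. The $F$-signature is therefore
\[
\lim_{e\to\infty}\frac1{q^2}\sum_{j=0}^{e-1}n_j\Bigl(b^j-\frac{b^j-1}{b-1}\Bigr)\alpha_{e-j}(f)
=(b+1)(b-2)\sum_{i\ge1}b^{-2i}\alpha_i(f).
\]

(iii) The block contributes $\ell(S/(K^{[q]}+(f^\mu)))=q^n\eta_{e-j}(f,K)$ to the cokernel of
$f+g$. Hence $\eta_e(f+g,K+(x,y))=q^{-2}\sum_{j<e}n_j\eta_{e-j}(f,K)$.
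\end{proof}

\section{A result on Hilbert--Kunz functions}\label{sec:hk}

The numbers $\alpha_e$ involve only the maximal ideal. We now show that, after adding variables,
they determine the Hilbert--Kunz function of any ideal in a strongly $F$-regular hypersurface.

\begin{thm}\label{thm:encode}
Let $F\in\m$ be a polynomial with $S/(F)$ strongly $F$-regular, and let $K=(F,k_1,\dots,k_r)$ be
$\m$-primary, with $r\ge1$. There are a power $P=b^j$, an integer $c$, and an $F$-pure polynomial
$\widetilde F$ in $n+r+3$ variables such that, for all $e\ge1$,
\begin{equation}\label{eq:encode}
\alpha_{e+j}(\widetilde F)=\frac{\alpha_{e+j}(F)}{P^2q}
+\frac{4}{P^{n+r+2}}\Bigl(\frac{c}{q^2}-\frac{\eta_e(F,K)}{q}\Bigr).
\end{equation}
\end{thm}

\begin{proof}
Choose $\theta_1,\dots,\theta_{n-1}\in K$ such that $J=(F,\theta_1,\dots,\theta_{n-1})$ is
$\m$-primary, and put $c=\ell(S/J)$. The ideals $I_j=(\m^{[b^j]}:F^{b^j-1})$ form a decreasing
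sequence. Their intersection is $(F)$, by Glassbrenner's criterion for strong $F$-regularity
\cite{Gl96}. By Chevalley's lemma there is $P=b^j\ge4$ with $I_j\subseteq J$. Both $S/I_j$ and
$S/J$ are Artinian Gorenstein rings, so $J=(I_j:\gamma)=(\m^{[P]}:\gamma F^{P-1})$ for some
$\gamma\in S$.

Put $Q=Pq$, and let $V$ be the ideal of $S/\m^{[Q]}$ generated by $F^{Q-1}$. As an $S$-module, $V$
is an Artinian Gorenstein quotient of $S$, of length $Q^n\alpha_{e+j}(F)$. By flatness of
Frobenius,
\[
(\m^{[Q]}:\gamma^qF^{Q-1})=(J^{[q]}:F^{q-1})=(F,\theta_1^q,\dots,\theta_{n-1}^q).
\]
So $\gamma^qV\cong S/(F,\theta_1^q,\dots,\theta_{n-1}^q)$, which has length $cq^{n-1}$. Choose
polynomials $h_i\equiv\gamma k_i\pmod{\m^{[P]}}$. Then
\begin{equation}\label{eq:rho}
\rho:=\ell\bigl((h_1^q,\dots,h_r^q)V\bigr)=cq^{n-1}-q^n\eta_e(F,K).
\end{equation}

Take new variables $u,v,t,w_1,\dots,w_r$ and put
\[
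\omega_i=\frac{(w_1\cdots w_r)^{P-1}}{w_i},\qquad
\varphi=\sum_{i=1}^rh_i\omega_i,\qquad
\widetilde F=F\cdot(uv+t^P+\varphi).
\]
These do not depend on $e$. Let $W=k[w_1,\dots,w_r]/(w_1^Q,\dots,w_r^Q)$. We first show that
\begin{equation}\label{eq:phi}
\varphi^{2q}=0\ \text{ on }V\otimes W,\qquad \rk(\varphi^q\mid V\otimes W)=2q^r\rho .
\end{equation}
The first assertion holds because $P\ge4$ implies $\omega_i\omega_l\in(w_1^P,\dots,w_r^P)$ for all
$i,l$. For the second, note that $W$ is free of rank $q^r$ over the subring $W_0$ generated by the
$w_i^q$. On $V\otimes W_0$, the operator $\varphi^q=\sum h_i^q\omega_i^q$ acts by
\[
\xi\otimes1\mapsto\sum_ih_i^q\xi\otimes\omega_i^q,\qquad
\xi\otimes w_i^q\mapsto h_i^q\xi\otimes(w_1\cdots w_r)^{Q-q},
\]
and it kills $\xi\otimes w$ for every other monomial $w$ of $W_0$. So its rank is the sum of the
ranks of the column $V\to V^r$ and the row $V^r\to V$ with entries $h_i^q$. The row has rank
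$\rho$. The column is its Matlis dual, because $V$ is Gorenstein, and has the same rank. This
proves \eqref{eq:phi}.

Now let $U=t^P+\varphi$ act on $M=V\otimes W\otimes k[t]/(t^Q)$. All Jordan blocks of $t^P$ on
$k[t]/(t^Q)$ have size $q$. By Lemma \ref{lem:block}, the block sizes $\lambda_i$ of $U$ are
divisible by $q$. Since $U^q=\varphi^q$ and $U^{2q}=0$, each $\lambda_i$ is $q$ or $2q$. Hence
\[
\sum_i\lambda_i^2=q\,\ell(M)+2q\rk(U^q\mid M)=qQ^{n+r+1}\alpha_{e+j}(F)+4q^{r+1}Q\rho .
\]
By Lemma \ref{lem:uv}, the left side is the rank of $(uv+U)^{Q-1}$ on
$M\otimes k[u,v]/(u^Q,v^Q)$. That rank is $Q^{n+r+3}\alpha_{e+j}(\widetilde F)$. It is positive, so
$\widetilde F$ is $F$-pure. Dividing by $Q^{n+r+3}$ and using \eqref{eq:rho} gives
\eqref{eq:encode}.
\end{proof}

Together with Section \ref{sec:jordan}, this reaches hypersurfaces that are only $F$-pure.

\begin{cor}\label{cor:span}
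Let $f\in S$ be an $F$-pure polynomial, let $K=(f,k_1,\dots,k_r)$ be $\m$-primary, and let
$\kappa\ge1$ be an integer. There are $F$-pure polynomials $f_1,f_2$, each in at most $n+r+7$
variables, such that
\[
\sum_{e\ge1}\frac{\ell\bigl(S/(K^{[q]}+(f))\bigr)}{b^{(n+\kappa+3)e}}
\ \in\ \QQ+\QQ\,A_{f_1}(b^{-\kappa})+\QQ\,A_{f_2}(b^{-\kappa}).
\]
\end{cor}

\begin{proof}
Put $F=f+g$ and $K'=K+(x,y)=(F,k_1,\dots,k_r,x,y)$. By Corollary \ref{cor:g}(i), Theorem
\ref{thm:encode} applies to $F$ and $K'$. It gives a polynomial $f_1=\widetilde F$ in $n+r+7$
variables. Let $X=b^{-\kappa}$. Multiplying \eqref{eq:encode} by $X^{e+j}$ and summing over $e\ge1$,
we get
\[
H_{F,K'}(X/b)\in\QQ+\QQ\,A_{f_1}(X)+\QQ\,A_F(X/b).
\]
Let $f_2=wF$, where $w$ is a new variable. Then $\alpha_e(f_2)=\alpha_e(F)/q$, so $f_2$ is $F$-pure
and $A_{f_2}(X)=A_F(X/b)$. By Corollary \ref{cor:g}(iii), $H_{F,K'}(X/b)$ is a positive rational
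multiple of $H_{f,K}(X/b^3)$, which is the sum in the statement.
\end{proof}

\section{A result on a K3 surface}\label{sec:k3}

For an ample Weil divisor $\Delta$ on a normal projective surface $Y$, write
\[
R(\Delta)=\bigoplus_{m\ge0}H^0(Y,\OO_Y(m\Delta)).
\]
This is a normal graded domain of dimension $3$, and
$H^{i+1}_{\m}(R(\Delta))=\bigoplus_{m\in\ZZ}H^i(Y,\OO_Y(m\Delta))$ for $i\ge1$; see \cite{Wa81}.
We abbreviate $H^i(Y,\OO_Y(Z))$ to $H^i(Z)$, and its dimension to $h^i(Z)$.

\begin{prop}\label{prop:k3}
There is a normal projective surface $Y$ over $k$, with Cartier divisors $h$ and $L$ and a Weil
divisor $H$, such that $h$ is ample, $h\sim2H$, and the following hold.
\begin{enumerate}
\item[(i)] Each of $R(h)$ and $R(H)$ is defined by one $F$-pure weighted homogeneous polynomial
in four variables.
\item[(ii)] Let $m,l\in\ZZ$. If $m>2\sqrt3\,|l|$, then $H^1(mH+lL)=H^2(mH+lL)=0$.
\item[(iii)] Put $c_m=2$ for even $m$ and $c_m=3/4$ for odd $m$. Then
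\[
h^1(mH+lL)=\begin{cases}3l^2-m^2/4-c_m&\text{if }m^2<12\,l^2,\\ 0&\text{otherwise.}\end{cases}
\]
\end{enumerate}
\end{prop}

\begin{proof}
\emph{The surface.} Let $\mathcal{W}\subset\PP^2\times\PP^2$ be the smooth threefold defined by
$\Lambda=x_0y_0+x_1y_1+x_2y_2$. Its two projections $\pi_1,\pi_2$ are $\PP^1$-bundles. For general
forms $D$ and $E$ of bidegrees $(1,1)$ and $(1,2)$, put
\[
Y=\mathcal{W}\cap\{D^2+x_0E=0\},\qquad H=\mathcal{W}\cap\{x_0=D=0\}.
\]
A general $D$ vanishes identically on no fibre of $\pi_1$ over the line $x_0=0$. So $H$ maps
isomorphically onto that line. We may also assume that $D$ does not vanish identically on the fibre
of $\pi_2$ over $(1:0:0)$. Fix such a $D$. Then $Y$ contains none of the fibres just mentioned.

The other fibres of $\pi_1$ form a two-dimensional family, and containing one of them imposes three
independent affine-linear conditions on $E$. Any other fibre of $\pi_2$ meets $\{x_0=0\}$ in one
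point, and it can lie in $Y$ only if that point is on $H$. Such fibres form a family of dimension at
most one, and containing one of them imposes two independent conditions on $E$. Hence both
projections $Y\to\PP^2$ are finite for general $E$. They are flat of degree $2$.

The linear system spanned by $D^2$ and all the $x_0E$ embeds $\mathcal{W}\setminus\{x_0=0\}$. By
Bertini's theorem, $Y$ is smooth away from $H$. At a point of $H$ the differential of $D^2+x_0E$ is
$E\,dx_0$, so $Y$ is smooth at all but finitely many points. It is an ample anticanonical divisor
on $\mathcal{W}$. Therefore $Y$ is a normal integral surface with $\omega_Y\cong\OO_Y$,
$H^1(\OO_Y)=0$ and $\chi(\OO_Y)=2$. The divisor of $x_0$ on $Y$ is $2H$.

By Fedder's criterion, $Y$ is $F$-split if $\prod_i(x_iy_i)^{p-1}$ has a nonzero coefficient in
$(\Lambda\cdot(D^2+x_0E))^{p-1}$. This is an open condition on $(D,E)$, and it holds for $D=0$,
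$E=x_2y_0y_2$. So our general $Y$ is $F$-split.

\emph{The ample classes.} Let $h_i=\pi_i^*\OO(1)$ on $Y$. These classes are ample, with
$h_1^2=h_2^2=2$ and $h_1h_2=4$. Let $\sigma_1$ be the canonical involution
$a\mapsto\operatorname{Tr}(a)-a$ of the double cover $\pi_1$. Then $h_2+\sigma_1^*h_2$ is the pullback
of the norm of $h_2$, so it is a multiple of $h_1$. Intersecting with $h_1$ gives
$\sigma_1^*h_2=4h_1-h_2$. In the same way $\sigma_2^*h_1=4h_2-h_1$.

Define $h_i$ for all $i\in\ZZ$ by $h_{i+1}=4h_i-h_{i-1}$. Then $\sigma_1^*h_i=h_{2-i}$ and
$\sigma_2^*h_i=h_{4-i}$, so every $h_i$ is ample. As $i\to\pm\infty$, their rays tend to the two
isotropic rays in the plane spanned by $h_1$ and $h_2$. Thus every rational class $Z$ in this plane
with $Z^2>0$ and $Zh_1>0$ is ample. Put
\[
h=h_1,\qquad L=h_2-2h_1 .
\]
Then $hL=0$ and $L^2=-6$. For $Z=mH+lL$ we obtain $Z^2/2=m^2/4-3l^2$.

\emph{Cohomology.} If $m>2\sqrt3\,|l|$, then $2Z$ is an ample Cartier divisor. Since $Y$ is normal and
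$F$-split, $\OO_Y(Z)$ is a direct summand of the Frobenius pushforward of $\OO_Y(p^aZ)$ for every
$a$. Serre vanishing, applied to $\OO_Y$ and $\OO_Y(Z)$, gives (ii). Serre duality reads
$h^i(Z)=h^{2-i}(-Z)$. So $h^1(Z)=0$ whenever $Z^2>0$, and also for $Z=0$.

The remaining case is $Z^2<0$. Then $Z$ has positive degree on some ample class and negative degree
on another. Hence $h^0(Z)=h^0(-Z)=0$ and $h^1(Z)=-\chi(Z)$. For even $m$, Riemann--Roch gives
$\chi(Z)=Z^2/2+2$. For odd $m$, write $Z=C-H$ with $C$ Cartier. As $H\cong\PP^1$ and $H^2=1/2$,
\[
\chi(Z)=\chi(C)-\chi(C|_H)=\tfrac12C^2+2-(CH+1)=\tfrac12Z^2+\tfrac34 .
\]
This proves (iii).

\emph{The rings.} Both rings are $F$-pure because $Y$ is $F$-split. They are Cohen--Macaulay because
$H^1(mH)=0$ for all $m$. The ring $R(h)$ is finite of rank $2$ over $k[x_0,x_1,x_2]$. The ring $R(H)$
is finite of rank $2$ over $k[\xi,x_1,x_2]$, where $\xi\in H^0(H)$ satisfies $\xi^2=x_0$. So each is
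free over a polynomial ring in three variables, with a homogeneous basis $1,w$. This proves (i).
\end{proof}

The next lemma turns this cohomology into Hilbert--Kunz functions, in the spirit of \cite{Br13}.

\begin{lem}\label{lem:ideals}
Let $\Delta\in\{h,H\}$, let $M$ be a multiple of $L$, and put $R=R(\Delta)$. There are an integer $c$
and homogeneous ideals $K_1,K_2\subset R$ of finite colength, each with at most six generators, such
that for all $q$,
\[
\ell(R/K_2^{[q]})-\ell(R/K_1^{[q]})=cq^3+\sum_{m\in\ZZ}h^1(m\Delta+qM).
\]
\end{lem}

\begin{proof}
Choose $a>0$ such that $ah+M$ and $ah-M$ are very ample. Take a curve $C\in|ah-M|$ and three sections
of $ah+M$ without common zero. Multiplying them by the equation of $C$ gives three elements of
$H^0(2ah)\subset R$. Let $I$ be the ideal they generate, and put $B=R/I^{[q]}$. The sheaf associated to
$I^{[q]}(m)$ is $\OO_Y(m\Delta-qC)$. Since $R$ is Cohen--Macaulay,
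\[
T_0:=H^0_\m(B)=\bigoplus_mH^0(m\Delta-qC)/(I^{[q]})_m,\qquad
T_1:=H^1_\m(B)=\bigoplus_mH^1(m\Delta-qC).
\]
As $-C\sim M-ah$, the sum in the statement equals $\ell(T_1)$.

There is a constant $c_0$, independent of $q$, such that $T_0$ and $T_1$ vanish in all degrees $m$ with
$|m|\ge c_0q$. For $T_1$ this follows from Proposition \ref{prop:k3}(iii). For $T_0$, tensor the Koszul
complex on the $q$th powers of the three sections with $\OO_Y(m\Delta-qC)$. The resulting exact
sequence shows that $(T_0)_m=0$ once
\[
H^1\bigl(m\Delta-qC-2q(ah+M)\bigr)=H^2\bigl(m\Delta-qC-3q(ah+M)\bigr)=0,
\]
and Proposition \ref{prop:k3}(ii) gives this for $m\ge c_0q$.

Choose homogeneous $\theta_1,\theta_2\in R$, of degree greater than $2c_0$, that form a system of
parameters for $R/I$. Put $K_i=I+(\theta_1,\theta_2)^i$ for $i=1,2$. Let $A=k[\theta_1^q,\theta_2^q]$,
with homogeneous maximal ideal $\mathfrak{a}$. Then $R/K_i^{[q]}=B/\mathfrak{a}^iB$. For degree reasons,
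$\mathfrak{a}T_1=0$ and $T_0\cap\mathfrak{a}B=0$.

Let $\overline B$ be the module of sections of $B$ on the punctured spectrum, so that
\[
0\to B/T_0\to\overline B\to T_1\to0
\]
is exact. The module $\overline B$ is finitely generated of depth $2$, so it is free over $A$. Its rank
is the multiplicity of $(\theta_1^q,\theta_2^q)$ on $B$. The localizations of $R$ at the minimal primes
of $I$ are discrete valuation rings. Hence this rank is $\varrho q^3$, where $\varrho$ is the
multiplicity of $(\theta_1,\theta_2)$ on $R/I$.

Since $\mathfrak{a}^i$ has $i+1$ minimal generators and $\mathfrak{a}T_1=0$, we have
$\Tor_1^A(T_1,A/\mathfrak{a}^i)\cong T_1^{\,i+1}$. Tensoring the exact sequence with $A/\mathfrak{a}^i$
now gives
\[
\ell(B/\mathfrak{a}^iB)=\ell(T_0)+\binom{i+1}{2}\varrho q^3+i\,\ell(T_1).
\]
Subtracting the case $i=1$ from the case $i=2$ proves the lemma, with $c=2\varrho$.
\end{proof}

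\section{Proof of the Main Theorem}

We keep the surface $Y$ of Proposition \ref{prop:k3}. The irrationality comes from one elementary fact.

\begin{lem}\label{lem:digits}
Let $v_e=5\lfloor\sqrt3\,b^e\rfloor+\lfloor2\sqrt3\,b^e\rfloor$, and let $\beta\ge6b$ be an integer. Then
$\sum_{e\ge1}v_e\beta^{-e}$ is irrational.
\end{lem}

\begin{proof}
The integers $d_e=v_{e+1}-bv_e$ satisfy $0\le d_e\le6(b-1)<\beta-1$. If the sum is rational, then so is
$\sum_{e\ge1}d_e\beta^{-e}$. The $d_e$ are the digits of this number in base $\beta$, so they are
eventually periodic. Then
\[
7\sqrt3=\lim_{e\to\infty}\frac{v_e}{b^e}=\frac{v_1}{b}+\sum_{e\ge1}\frac{d_e}{b^{e+1}}
\]
is rational, which is absurd.
\end{proof}

\begin{proof}[Proof of Main Theorem]
Let $\kappa\in\{1,2\}$ and $\beta=b^{\kappa+7}$, so that $\beta\ge6b$. Let $\mathcal{V}$ be the $\QQ$-span of
$1$ and the numbers $A_f(b^{-\kappa})$, where $f$ runs over the $F$-pure polynomials in at most $17$
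variables. We show that $\mathcal{V}\ne\QQ$.

By Proposition \ref{prop:k3}(iii),
\begin{align*}
u_e&:=\sum_{m}h^1(mh+2qL)=\sum_{m^2<12q^2}(12q^2-m^2-2),\\
u'_e&:=\sum_{m}h^1(mH+qL)=\sum_{m^2<12q^2}\bigl(3q^2-m^2/4-c_m\bigr).
\end{align*}
Apply Lemma \ref{lem:ideals} to $(\Delta,M)=(h,2L)$ and to $(\Delta,M)=(H,L)$. By Proposition
\ref{prop:k3}(i), Corollary \ref{cor:span} applies to each of the four resulting ideals, with $n=4$ and
$r\le6$. Since $\sum_eq^3\beta^{-e}$ is rational, we conclude that $\sum_eu_e\beta^{-e}$ and
$\sum_eu'_e\beta^{-e}$ lie in $\mathcal{V}$.

The two sums defining $u_e$ and $u'_e$ run over the same integers $m$, and their quadratic parts are
proportional. Thus $u_e-4u'_e=\sum_{m^2<12q^2}(4c_m-2)$. An even $m$ contributes $6$ and an odd $m$
contributes $1$. There are $2\lfloor2\sqrt3\,q\rfloor+1$ values of $m$, of which
$2\lfloor\sqrt3\,q\rfloor+1$ are even. Therefore
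\[
u_e-4u'_e=2v_e+6 .
\]
It follows that $\sum_ev_e\beta^{-e}\in\mathcal{V}$, and this number is irrational by Lemma
\ref{lem:digits}. So there is an $F$-pure polynomial $f$, in at most $17$ variables, for which
$A_f(b^{-\kappa})$ is irrational.

For (a), take $b=p$, $\kappa=1$ and $G=f+g$, and apply Corollary \ref{cor:g}(i). For (b), take $\kappa=2$ and
$G=f^{b-1}+g$, and apply Corollary \ref{cor:g}(ii).
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:fractal}]
Let $G$ be as in part (b) of the Main Theorem, and suppose that $\phi_G$ is a $p$-fractal. The operator
$(\Theta\phi)(t)=\phi((t+1)/b)$ preserves the finite-dimensional $\QQ$-vector space in the definition. So the
rational numbers
\[
y_e=(\Theta^e\phi_G)(0)=\phi_G\Bigl(\frac{(q-1)/(b-1)}{q}\Bigr)
\]
satisfy a linear recurrence over $\QQ$, and $\sum_ey_eX^e\in\QQ(X)$. The $y_e$ converge to
$1-s(S,G^{1/(b-1)})$. This limit equals $\lim_{X\to1^-}(1-X)\sum_ey_eX^e$, so it is rational. This
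contradicts the choice of $G$.
\end{proof}

The proof builds a finite list of polynomials and shows that at least one of them works; it does not say
which. It also does not decide whether an $F$-signature can be transcendental, and it leaves Monsky's
conjecture on $uv+x^3+y^3+xyz$ untouched.

\end{document}
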